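\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cpc}{\operatorname{cap}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Subdeterminant Maximization: the Optimal Exponent for Partition
Matroids and a $4^k$-Approximation for All Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well $\det(A_{B,B})$ can be maximized over the bases $B$ of a
rank-$k$ matroid, when $A$ is positive semidefinite. We give a randomized
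$(1+\eps)4^k$-approximation for every matroid, improving on the best known
ratio $e^{2k+o(k)}$. For partition matroids, and for all matroids represented
over the rationals, the ratio is $(1+\eps)e^k$. We then show that the base $e$
is optimal: for every $c<e$, a $c^k$-approximation is NP-hard for partition
matroids, and also for uniform matroids. The analysis of the algorithm
interpolates between a fractional solution and a random base. The hardness
proof combines smooth Label Cover with the Marchenko--Pastur law.
\end{abstract}

\section{Introduction}
Let $A$ be an $n\times n$ positive semidefinite (PSD) matrix and let $M$ be a
matroid of rank $k$ on $[n]$. Subdeterminant maximization asks for a base $B$
of $M$ for which $\det(A_{B,B})$ is largest. If $A$ is the Gram matrix of
$v_1,\dots,v_n\in\R^d$, this is the squared volume spanned by the chosen
vectors. The problem is closely tied to finding a largest simplex, to
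inference in determinantal point processes, and to experimental design.

For uniform matroids, Nikolov~\cite{Nik15} gave an $e^{k+o(k)}$-approximation,
and a $c^k$-approximation is NP-hard for some $c>1$~\cite{Kou06,CM13,DEFM15}.
For other matroids, the first simply exponential bounds applied only to the
optimum \emph{value}. It can be estimated within $e^k$ for partition
matroids~\cite{NS16}, and more generally for matroids that support a real
stable polynomial~\cite{AO17}. Anari, Oveis Gharan and Vinzant~\cite{AOV18}
obtained the factor $e^{2k}$ for all matroids.

\medskip
{\bf Finding a good base.}
Brown et al.~\cite{BLPST22} gave a $k^{O(k)}$-approximation for all matroids.
Bansal and Xu~\cite{BX26}, and independently Sun and Vondr\'ak~\cite{SV26},
recently obtained $e^{O(k)}$ for partition matroids. Bansal, Li, Singh and
Xu~\cite{BLSX26} then gave a deterministic $e^{14k+\eps}$-approximation for
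all matroids. They also observed~\cite[Remark~1.4]{BLSX26} that the new
counting algorithm of Chen and Liu~\cite{CL26} makes the estimation bounds
constructive, through conditional expectations as in~\cite{AOSS17}. This gives
a randomized $e^{2k+o(k)}$-approximation, the best ratio we know of for
general matroids.

These results leave the base of the exponential undetermined. To our
knowledge it was open even for uniform matroids.

\subsection{Our Results}
Our first result lowers the base for general matroids from
$e^2\approx 7.39$ to $4$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that takes a rational PSD matrix $A$, a
matroid $M$ of rank $k$ and $\eps>0$, runs in time polynomial in the input
size and $1/\eps$, and with probability at least $3/4$ outputs a base $B$ with
$\det(A_{B,B})\ge(1-\eps)\,c^{-k}\,\OPT$. Here
\begin{enumerate}
\item[(i)] $c=4$ if $M$ is any matroid, given by an independence oracle;
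\item[(ii)] $c=e$ if $M$ is given by a representation over $\mathbb Q$, and in
particular if $M$ is a partition matroid.
\end{enumerate}
\end{theorem}

The proof also covers the design problem, where $M$ has rank larger than $d$
and the objective is $\det(\sum_{i\in B}v_iv_i^\top)$. There the ratios are
$(1+\eps)4^d$ and $(1+\eps)e^d$. It also gives a deterministic
$(1+\eps)4^k$-estimate of the optimum value for every matroid, improving the
factor $e^{2k}$ of~\cite{AOV18}.

Our second result shows that the base in (ii) cannot be lowered. Write $V_S$
for the matrix with columns $v_i$, $i\in S$.

\begin{theorem}\label{thm:hard}
Fix $\eps>0$. Given $v_1,\dots,v_n\in\mathbb Q^d$ and a partition of $[n]$
into $d$ parts, it is NP-hard to distinguish the following cases.
\begin{itemize}
\item[] {\bf Yes:} some transversal of the partition is an orthonormal basis.
\item[] {\bf No:} $\det(V_S)^2\le e^{-(1-\eps)d}$ for every $S\subseteq[n]$
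with $|S|=d$.
\end{itemize}
Hence for every $c<e$, a $c^k$-approximation is NP-hard both for partition
matroids and for uniform matroids.
\end{theorem}

So, unless $\mathrm{NP}=\mathrm{RP}$, the best possible constant in the
$e^{O(k)}$ guarantee of~\cite{BX26,SV26} is exactly $1$, and Nikolov's
algorithm has the optimal base. The same holds for his
$e^{d/2+o(d)}$-approximation of the largest simplex, because a simplex with
vertices in $\{0,v_1,\dots,v_n\}$ has volume at most
$(d+1)\max_S|\det V_S|/d!$. For general matroids we do not close the gap: the
optimal base lies between $e$ and $4$.

The new contributions are Theorem~\ref{thm:hard} and the inequality behind the
constant $4$ (Theorem~\ref{thm:round}). The passage from such an inequality to
an algorithm is that of~\cite[Remark~1.4]{BLSX26}, and it relies on the
preprint~\cite{CL26}. Part (ii) of Theorem~\ref{thm:main} can also be obtained
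by applying that remark to the inequalities of~\cite{NS16,AO17}. Neither
Theorem~\ref{thm:hard} nor the estimation result uses~\cite{CL26}.

\subsection{Technical Overview}
{\bf The algorithm.}
We solve a max-min relaxation and consider a random base $B$ whose marginals
match the fractional solution. The task is to bound the expected determinant
from below. The proofs in~\cite{AO17,AOV18} process one element at a time, and
each step uses a correlation inequality between two variables. For stable
polynomials the correlation is nonpositive. For general matroids one only knows
that an odds ratio is at most $2$, and this is paid for at every step.

We instead move all elements together. At time $\theta\in[0,1]$, a $\theta$
fraction of the $k$ dimensions is supplied by $B$, and the rest by a
deterministic fractional point $u$. One coordinate of $u$ can be decreased, in
general below zero, until $u$ reaches the boundary of the hyperbolicity cone.
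Applying the correlation inequality at that boundary point reduces the factor
$2$ to $1+\theta$ on average. The total loss per dimension is then
$e\cdot\exp\int_0^1\log(1+\theta)\,d\theta=4$.

{\bf The hardness.}
An orthonormal basis has squared determinant $1$, while $d$ random unit vectors
give about $e^{-d}$. We therefore want consistent labelings to give orthogonal
matrices, and all choices in an unsatisfiable instance to look random. Label
Cover was already used in~\cite{CM13}. To reach the base $e$ we need the
ambient dimension to equal the number of chosen vectors.

We achieve this with a product of two block-diagonal orthogonal matrices. The
first spreads each vector of a left vertex over its edges. The second rotates
the coordinates at each right vertex by a matrix that depends on the projected
label. In an unsatisfiable instance, a typical right vertex sees many labels,
and so many independent rotations. A resolvent computation then gives the
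Marchenko--Pastur value $e^{-d}$. Finally, a regularized log-determinant is
nearly a sum of local terms, so one constant-size list of rotations works for
all instances.

\medskip
{\bf Organization.}
Section~\ref{sec:program} sets up the relaxation, and
Section~\ref{sec:interp} proves the rounding inequality.
Section~\ref{sec:alg} proves Theorem~\ref{thm:main}.
Section~\ref{sec:hard}, which can be read on its own, proves
Theorem~\ref{thm:hard}. Two auxiliary statements used there are proved in the
appendices.

\section{The Geometric Program}\label{sec:program}
We work with a slightly more general problem. Let $M$ have rank
$r\ge k\ge1$ and base polytope $P(M)$. Write $x^S=\prod_{i\in S}x_i$, and
define
\[
 p(x):=\sum_{|S|=k}\det(A_{S,S})\,x^S,\qquad f(B):=p(\one_B),\qquad
 \OPT:=\max_{B\text{ base of }M}f(B).
\]
For $r=k$ this is subdeterminant maximization. For $k=d$ it is the design
problem, by the Cauchy--Binet formula. Below, $\circ$ is the coordinatewise
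product, and $\log$ and $\exp$ act on vectors coordinatewise.

\subsection{Stable and Lorentzian Polynomials}
A real polynomial is \emph{stable} if it has no zero with all coordinates in
the open upper half-plane. We use the following standard facts about stable
polynomials~\cite{COSW04,Wag11} and Lorentzian polynomials~\cite{BH20}. In the
closure statements the result may be the zero polynomial.
\begin{enumerate}
\item[(F1)] The coefficients of a homogeneous stable polynomial have a common
sign. If they are nonnegative, the polynomial is Lorentzian. The basis
generating polynomial of any matroid is Lorentzian.
\item[(F2)] A Lorentzian polynomial is homogeneous, has nonnegative
coefficients, and is log-concave on the positive orthant. If it is
multiaffine, its support is the set of bases of a matroid.
\item[(F3)] Both classes are closed under products, partial derivatives,
nonnegative scaling of variables, polarization, and taking the multiaffine
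part. Stability is also preserved by fixing a variable to a real value, and by
replacing every $x^S$ with $x^{[n]\setminus S}$ in a homogeneous multiaffine
polynomial.
\item[(F4)] (G\aa rding~\cite{Gar59}.) Let $g$ be homogeneous and stable. The
connected component $\mathcal C$ of $\{x\in\R^n:g(x)\ne0\}$ containing
$\R^n_{>0}$ is an open convex cone, the \emph{hyperbolicity cone}, and $g$ has
no zero with imaginary part in $\mathcal C$.
\end{enumerate}
The polynomial $p$ is stable, as it is the coefficient of $w^{n-k}$ in the
stable polynomial $\det(wI+A^{1/2}\diag(x)A^{1/2})$.

For a polynomial $g$ with nonnegative coefficients and $\alpha\ge0$, the
\emph{capacity} is
$\cpc_\alpha(g):=\inf_{y>0}g(y)/\prod_iy_i^{\alpha_i}$. It is positive exactly
when $\alpha$ lies in the Newton polytope of $g$.

\subsection{The Relaxation}
For $x\in P(M)$, let
\[
 \psi(x,z):=\log p(x\circ e^{-z})+\ip{x}{z},\qquad
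 F(x):=\inf_{z\ge0}\psi(x,z).
\]
The relaxation is $\max_{x\in P(M)}F(x)$. For $r=k$ it is the program used
in~\cite{BLSX26}, which builds on~\cite{NS16,AO17}. The function $\psi$ is
concave in $x$ by (F2), and convex in $z$. In particular $F$ is concave.

\begin{lemma}\label{lem:dual}
For every base $B$ we have $F(\one_B)=\log f(B)$. If $F(x)>-\infty$, there is
$\alpha$ with $0\le\alpha\le x$ and $\sum_i\alpha_i=k$ such that
\[
 F(x)=\log\cpc_\alpha(p)+\ip{\alpha}{\log x}\qquad(\text{with }0\log0=0).
\]
\end{lemma}
\begin{proof}
We have
$e^{\psi(\one_B,z)}=\sum_{S\subseteq B,\,|S|=k}\det(A_{S,S})e^{z(B\setminus S)}$,
which is smallest at $z=0$. For the second claim, note that
\[
 F(x)=\inf_{z\in\R^n}\ \max_{0\le\alpha\le x}\
 \bigl[\log p(x\circ e^{-z})+\ip{\alpha}{z}\bigr].
\]
Indeed, the largest value of $\ip{\alpha}{z}$ is $\ip{x}{z_+}$, and replacing
$z$ by its positive part $z_+$ does not increase the first term. By Sion's
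minimax theorem we may exchange $\inf$ and $\max$. For the maximizing
$\alpha$, the substitution $y=x\circ e^{-z}$ gives the formula. As $p$ is
homogeneous and $F(x)$ is finite, $\sum_i\alpha_i=k$.
\end{proof}

\subsection{Bounded Scalings}
The next lemma lets us restrict $z$ to a box. Bounds of this kind are known in
greater generality~\cite{SV19}.

\begin{lemma}\label{lem:box}
Let $N$ be a matroid on $[n]$ whose bases have weights
$c_S\in[e^{-L},e^L]$. Suppose $x\ge x'$ for some $x'\in P(N)$, and let
$\phi(z):=\log\sum_Sc_Se^{-z(S)}+\ip{x}{z}$. For $0<\eps<1$ put
$R:=n(2L+n+\log(1/\eps))$. Then
\[
 -L\le\inf_{z\ge0}\phi(z)\qquad\text{and}\qquad
 \min_{z\in[0,R]^n}\phi(z)\le\inf_{z\ge0}\phi(z)+\eps .
\]
\end{lemma}
\begin{proof}
Write $z\ge0$ as $\sum_jg_j\one_{T_j}$, with $g_j>0$ and a chain of at most $n$
sets $T_j$. Let $m_j$ be the minimum of $|S\cap T_j|$ over bases $S$. Then
$x(T_j)\ge m_j$, and the greedy algorithm gives one base $S_0$ attaining every
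$m_j$. Now
\[
 \phi(z)=\log\sum_Sc_Se^{-\sum_jg_j(|S\cap T_j|-m_j)}
 +\sum_jg_j\bigl(x(T_j)-m_j\bigr)\ \ge\ \log c_{S_0}.
\]
Replace each $g_j$ by $\min(g_j,R/n)$. The last sum does not increase. Every
term inside the logarithm that changes becomes at most $e^{L-R/n}$, so these
terms total at most $\eps c_{S_0}$. Thus $\phi$ grows by at most $\eps$.
\end{proof}

\section{Continuous Interpolation}\label{sec:interp}
Let $\nu$ be a probability distribution whose support is the set of bases of
$M$, and let
\[
 h(y):=\sum_B\nu(B)y^B,\qquad h^*(y):=\sum_B\nu(B)y^{[n]\setminus B}.
\]
We treat two cases together. In the first, $h^*$ is Lorentzian and we set
$(\kappa,c)=(2,4)$. In the second, $h^*$ is stable and we set
$(\kappa,c)=(1,e)$.

\begin{theorem}[Rounding inequality]\label{thm:round}
For every $x\in P(M)$,
\[
 \E_{B\sim\nu}f(B)\ \ge\ c^{-k}\,e^{F(x)}\,\cpc_x(h).
\]
\end{theorem}
The proof uses only that $p$ is homogeneous, multiaffine and stable, with
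nonnegative coefficients. The idea of integrating a correlation inequality
over a density parameter appears in Csikv\'ari's work on
matchings~\cite{Csi16}.

\subsection{The Interpolating Polynomial}
For $u,t,y\in\R^n_{>0}$, define
\[
 Z(u,t,y):=\sum_B\nu(B)\,y^B\,p(u+t\circ\one_B).
\]
Its monomials define a probability distribution, with marginals
\[
 \xi_i:=u_i\,\partial_{u_i}\log Z,\qquad
 \tau_i:=t_i\,\partial_{t_i}\log Z,\qquad
 \beta_i:=y_i\,\partial_{y_i}\log Z .
\]
We also need the leverage scores of $u$ alone,
$\ell_i:=u_i\,\partial_ip(u)/p(u)$. By homogeneity, $\sum_i\ell_i=k$.

\subsection{Correlation at the Boundary of the Cone}
\begin{lemma}\label{lem:corr}
If $\xi_i,\tau_i>0$, then $\xi_i\le\ell_i$ and
\[
 \frac{u_i}{t_i}\ \ge\ \frac{\xi_i}{\tau_i}\cdot
 \frac{\beta_i-\tau_i}{\kappa-(\kappa-1)\,\xi_i/\ell_i}.
\]
\end{lemma}
\begin{proof}
Since $\xi_i>0$, the polynomial $p$ depends on its $i$th variable, so
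$\ell_i>0$. Let $s:=u_i/\ell_i=p(u)/\partial_ip(u)$ and $u':=u-se_i$. Define
\[
 g(X,Y):=\sum_B\nu(B)\,y^B\,Y^{\one[i\notin B]}\,
 p\bigl(u'+Xe_i+t\circ\one_{B\setminus\{i\}}\bigr)
 =g_{00}+g_{10}X+g_{01}Y+g_{11}XY .
\]
We claim that the four coefficients are nonnegative and that
\begin{equation}\label{eq:rayleigh}
 g_{00}\,g_{11}\le\kappa\,g_{10}\,g_{01}.
\end{equation}

As $p$ is multiaffine, $p(u-s'e_i)=p(u)-s'\partial_ip(u)>0$ for $0\le s'<s$.
So $u'$ lies in the closure of the hyperbolicity cone $\mathcal C$ of $p$. We
have $\overline{\mathcal C}+\R^n_{>0}\subseteq\mathcal C$, so by (F4) the
polynomial $p(w_0u'+w)$ in the variables $w_0,w_1,\dots,w_n$ is stable. It is
homogeneous and equals $p(w)$ at $w_0=0$. By (F1) its coefficients are
nonnegative.

Polarize this polynomial in $w_0$, which makes it multiaffine. Substitute
$w_i=X$, and $w_j=t_jY_j$ for $j\ne i$. Multiply by
$\sum_B\nu(B)y^B\prod_{j\notin B}Y_j$, which is a rescaling of $h^*$, and take
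the multiaffine part. The last operation keeps a monomial of the first factor
together with a base $B$ exactly when every $Y_j$ in the monomial has
$j\in B$. Hence, if we put $Y_i=Y$ and set all variables other than $X,Y$ to
$1$, we obtain $g$.

By (F1)--(F3), $g$ has nonnegative coefficients and is log-concave, and it is
stable when $h^*$ is. If $g_{00}=0$, then \eqref{eq:rayleigh} is trivial.
Otherwise the Hessian of $\log g$ at the origin is negative semidefinite. Its
determinant is then nonnegative, which says
$|g_{00}g_{11}-g_{10}g_{01}|\le g_{10}g_{01}$. This is \eqref{eq:rayleigh} for
$\kappa=2$, as in~\cite{AOV18}. For stable $g$, \eqref{eq:rayleigh} with
$\kappa=1$ is the Rayleigh inequality~\cite{Bra07}. This proves the claim.

Divide $g$ by $Z(u,t,y)$. In $Z$, bases containing $i$ are evaluated at
$X=s+t_i$ and the others at $X=s$. Therefore
\[
 \beta_i=g_{00}+g_{10}(s+t_i),\qquad 1-\beta_i=g_{01}+g_{11}s,\qquad
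 \tau_i=t_ig_{10},\qquad \xi_i=u_i(g_{10}+g_{11}).
\]
Put
\[
 \omega:=s(g_{10}+g_{11})=\frac{\xi_i}{\ell_i},\qquad
 \sigma:=\frac{g_{10}}{g_{10}+g_{11}}=\frac{u_i\tau_i}{t_i\xi_i}.
\]
Then $g_{00}+g_{01}=1-\omega-\tau_i$, so $\omega\le1$. By \eqref{eq:rayleigh},
$g_{00}(g_{10}+g_{11})\le\kappa g_{10}(g_{00}+g_{01})$, and so
$g_{00}\le\kappa\sigma(1-\omega)$. Finally,
\[
 \beta_i-\tau_i=g_{00}+\sigma\omega\le\sigma\bigl(\kappa-(\kappa-1)\omega\bigr),
\]
which rearranges to the stated bound.
\end{proof}

\subsection{Integrating the Bound}
\begin{proof}[Proof of Theorem~\ref{thm:round}]
Assume $F(x)>-\infty$ and take $\alpha$ from Lemma~\ref{lem:dual}. For
$\theta\in[0,1]$, let
\[
 G_\theta(u,t,y):=\log Z-(1-\theta)\ip{\alpha}{\log u}
 -\theta\ip{\alpha}{\log t}-\ip{x}{\log y},\qquad
 \Psi(\theta):=\inf_{u,t,y>0}G_\theta .
\]
We have $Z\ge p(u)h(y)$. Also, $Z\to\E_\nu f(B)$ when $t=y=\one$ and $u\to0$.
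These facts give
\begin{equation}\label{eq:ends}
 \Psi(0)\ge\log\cpc_\alpha(p)+\log\cpc_x(h)>-\infty,\qquad
 \Psi(1)\le\log\E_\nu f(B).
\end{equation}

{\bf $\Psi$ is finite.}
Let $N$ be the support matroid of $p$, so that $\alpha\in P(N)$. On three
copies of $[n]$, consider the direct sum of $N$, the dual of $M$, and the
uniform matroid of rank $r-k$. The vector $(\alpha,\one-x,x-\alpha)$ lies in
its base polytope. It also lies in the base polytope of the partition matroid
that selects one copy of each element. By the matroid intersection
theorem~\cite{Edm70}, it is a convex combination of common bases. These have
the form $(S,[n]\setminus B,B\setminus S)$, where $S\subseteq B$ are bases of
$N$ and $M$. Each such pair gives a monomial $t^Sy^B$ of $Z$. So
$(0,\alpha,x)$ lies in the Newton polytope of $Z$, and $\Psi(1)>-\infty$.
Since $G_\theta=(1-\theta)G_0+\theta G_1$, every $\Psi(\theta)$ is finite.

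{\bf The slope of $\Psi$.}
Fix $0<\theta<1$ and a minimizing sequence for $G_\theta$. In logarithmic
coordinates $G_\theta$ is bounded below and has bounded Hessian, so its
gradient tends to zero along the sequence. That is,
\[
 \xi\to(1-\theta)\alpha,\qquad\tau\to\theta\alpha,\qquad\beta\to x .
\]
Pass to a subsequence on which $\ell\to\ell^*$. In what follows, $i$ ranges
over the support of $\alpha$. Lemma~\ref{lem:corr} gives
$\ell^*_i\ge(1-\theta)\alpha_i>0$. Moreover
$\beta_i-\tau_i\to x_i-\theta\alpha_i\ge(1-\theta)x_i$. Let
$\Delta:=\sum_i\alpha_i\log(u_i/t_i)$. By Lemma~\ref{lem:corr},
\[
 \liminf\Delta\ \ge\ \ip{\alpha}{\log x}+k\log\frac{(1-\theta)^2}{\theta}
 -\sum_i\alpha_i\log\Bigl(\kappa-(\kappa-1)(1-\theta)\frac{\alpha_i}{\ell_i^*}\Bigr).
\]
As $\sum_i\ell_i^*\le k=\sum_i\alpha_i$, Cauchy--Schwarz gives
$\sum_i\alpha_i^2/\ell^*_i\ge k$. By Jensen's inequality with weights
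$\alpha_i/k$, the last sum is at most $k\log(1+(\kappa-1)\theta)$. Thus
\[
 \liminf\Delta\ \ge\ \chi(\theta):=\ip{\alpha}{\log x}
 +k\log\frac{(1-\theta)^2}{\theta\,(1+(\kappa-1)\theta)} .
\]
For $0\le\theta'<\theta$ we have
$\Psi(\theta')\le G_{\theta'}=G_\theta-(\theta-\theta')\Delta$ at every point
of the sequence. In the limit,
\[
 \Psi(\theta)-\Psi(\theta')\ge(\theta-\theta')\,\chi(\theta).
\]

{\bf Summing.}
It follows that $\Psi(1-1/m)-\Psi(0)\ge\frac1m\sum_{j=1}^{m-1}\chi(j/m)$ for
every $m\ge2$. The function $\chi$ is monotone and integrable, so these sums
converge to its integral. The function $\Psi$ is an infimum of continuous
functions of $\theta$, so $\limsup_m\Psi(1-1/m)\le\Psi(1)$. Hence
\[
 \Psi(1)-\Psi(0)\ge\ip{\alpha}{\log x}-k
 -k\int_0^1\log(1+(\kappa-1)\theta)\,d\theta
 =\ip{\alpha}{\log x}-k\log c,
\]
using $\int_0^1\log(1+\theta)\,d\theta=\log4-1$. Now apply \eqref{eq:ends} and
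Lemma~\ref{lem:dual}.
\end{proof}

\section{Polynomial-time Rounding}\label{sec:alg}
We now prove Theorem~\ref{thm:main}, for all $r\ge k$. It is enough to lose a
factor $1-O(\eps)$ beyond $c^{-k}$. We use the following form of the
approximation scheme for log-concave subset convolution.

\begin{theorem}[Chen and Liu~\cite{CL26}]\label{thm:CL}
Let $\mu_1,\mu_2:2^{[n]}\to\R_{\ge0}$ have log-concave generating polynomials.
Suppose we are given evaluation oracles, one set in the support of each
function, and a bound $\mathcal R$ on the ratio of any two nonzero values of
each. Then $\sum_S\mu_1(S)\mu_2([n]\setminus S)$ can be estimated within a
factor $1\pm\eps$, with probability $1-\delta$, in time polynomial in $n$,
$\log\mathcal R$, $1/\eps$ and $\log(1/\delta)$.
\end{theorem}

\subsection{Initialization}
Delete the loops of $M$ and scale $A$ to be integral. If $\OPT=0$ any base will
do, so assume $\OPT\ge1$. Replace $A$ by $A+\eta I$, where $\eta>0$ has
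polynomial bit length and is so small that each $f(B)$ grows by at most
$\eps4^{-k}$. This costs at most $\eps c^{-k}\OPT$ in the final guarantee.

In case (i), set $\rho(B):=1$ for every base. In case (ii), let $\Phi$ be an
$r\times n$ rational matrix representing $M$, and set
$\rho(B):=\det(\Phi_B)^2$. For a partition matroid, $\Phi$ can be a direct sum
of Vandermonde matrices. All weights $\rho(B)$, and all $k\times k$ principal
minors of $A$, lie in $[e^{-L},e^L]$ for a polynomially bounded $L$.

\begin{lemma}\label{lem:solve}
A point $x\in P(M)$ with $F(x)\ge\log\OPT-3\eps$, and the value $F(x)$ up to an
additive $2\eps$, can be computed in deterministic polynomial time.
\end{lemma}
\begin{proof}
Let $\bar x$ be the average of $n$ bases that together cover $[n]$, so
$\bar x\ge\one/n$. Lemma~\ref{lem:box} applies to $\psi(x,\cdot)$ for positive
$x\in P(M)$, with $N$ uniform of rank $k$, $x'=(k/r)x$ and
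$c_S=\det(A_{S,S})x^S$. In particular $F(\bar x)\ge-L-n^2$. Also
$\log\OPT\le L+n$.

Let $\gamma:=\eps/(2L+2n^2)$ and $K:=(1-\gamma)P(M)+\gamma\bar x$. By
concavity and Lemma~\ref{lem:dual}, $\max_KF\ge\log\OPT-\eps$. On $K$ all
coordinates are at least $\gamma/n$. So by Lemma~\ref{lem:box}, there is a
polynomially bounded $R$ such that restricting $z$ to $[0,R]^n$ changes $F$ by
at most $\eps$ on $K$. On $K\times[0,R]^n$ the partial derivatives of $\psi$
are at most $n/\gamma+R$ in absolute value. We can evaluate $p(x)$ from the
characteristic polynomial of $\diag(x)A$, and we can optimize linear functions
over $K$. Standard convex optimization therefore solves the restricted max-min
problem to accuracy $\eps$.
\end{proof}

\subsection{Matching the Marginals}
For $z\in\R^n$, let $\nu_z(B)\propto\rho(B)e^{-z(B)}$, with generating
polynomial $h_z$. In case (i), $h_z^*$ is a rescaled basis polynomial of the
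dual matroid, so it is Lorentzian. In case (ii), $h_z$ is a rescaling of the
stable polynomial $\det(\Phi\diag(y)\Phi^\top)$, so $h_z^*$ is stable by (F3).
Thus Theorem~\ref{thm:round} applies to $\nu_z$.

Let $x$ be the point from Lemma~\ref{lem:solve}, and let
$\phi(z):=\log\sum_B\rho(B)e^{-z(B)}+\ip{x}{z}$. From the definition of
capacity, $\log\cpc_x(h_z)=\inf\phi-\phi(z)$. So
\begin{equation}\label{eq:expect}
 \log\E_{\nu_z}f(B)\ \ge\ F(x)-k\log c-\bigl(\phi(z)-\inf\phi\bigr).
\end{equation}
Letting $\phi(z)\to\inf\phi$ shows $F(x)\le\log\OPT+k\log c$. Together with
Lemma~\ref{lem:solve}, this gives the deterministic estimate announced in the
introduction.

\begin{lemma}\label{lem:count}
Let $\|z\|_\infty$ be polynomially bounded, and let $\mathcal E$ be an event of
the form $\{I\subseteq B,\ B\cap J=\emptyset\}$. We can test whether
$\nu_z(\mathcal E)>0$. If so, both $\nu_z(\mathcal E)$ and
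$\E_{\nu_z}[f(B)\mid\mathcal E]$ can be estimated to inverse-polynomial
relative error in randomized polynomial time.
\end{lemma}
\begin{proof}
The greedy algorithm finds a base in $\mathcal E$ if there is one. Let
$\mu_2([n]\setminus B):=\rho(B)e^{-z(B)}$ for bases $B\in\mathcal E$, and let
$\mu_2$ vanish elsewhere. Up to a constant, its generating polynomial comes
from $h_z^*$ by setting $y_i=0$ for $i\in I$ and applying $y_j\partial_j$ for
$j\in J$. So it is Lorentzian.

Let $\mu_1$ be supported on all $r$-sets, with either $\mu_1(B)=1$ or
$\mu_1(B)=f(B)$. In the first case its generating polynomial is the elementary
symmetric polynomial of degree $r$. In the second it is the multiaffine part of
$p(y)\sum_{|T|=r-k}y^T$. Both are Lorentzian. The desired quantities are ratios
of sums covered by Theorem~\ref{thm:CL}, with $I=J=\emptyset$ giving the
normalizing constant.
\end{proof}

The convex function $\phi$ is invariant under adding multiples of $\one$. By
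Lemma~\ref{lem:box}, it comes within $\eps$ of its infimum in a box of
polynomial side length. Its gradient is
$x-\E_{\nu_z}\one_B\in[-1,1]^n$, which Lemma~\ref{lem:count} estimates to any
inverse-polynomial accuracy. So projected gradient descent finds a polynomially
bounded $z$ with $\phi(z)\le\inf\phi+2\eps$. Rounding each $e^{-z_i}$ to a
rational number only perturbs $z$ by an arbitrarily small inverse-polynomial
amount.

\subsection{The Final Algorithm}
Compute $x$ and $z$ as above. By \eqref{eq:expect},
$\E_{\nu_z}f(B)\ge e^{-5\eps}c^{-k}\OPT$. For $i=1,\dots,n$, decide whether
$i\in B$ as follows. Among the options that have positive probability given the
earlier decisions, take the one with the larger estimated conditional
expectation of $f$. With relative error $\eps/n$ in Lemma~\ref{lem:count}, each
decision keeps a $1-2\eps/n$ fraction of the conditional expectation. The final
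base has $f(B)\ge(1-O(\eps))c^{-k}\OPT$. Only polynomially many estimates are
made, so we can ensure that all are accurate with probability $3/4$. This
proves Theorem~\ref{thm:main}.

\section{Optimal Hardness}\label{sec:hard}
We now prove Theorem~\ref{thm:hard}. A Label Cover instance is a bipartite
graph $(U,W,E)$, two alphabets $\Sigma$ and $\Lambda$, and a map
$\pi_e:\Sigma\to\Lambda$ for each edge. A labeling
$(a_u)_{u\in U},(\lambda_w)_{w\in W}$ satisfies the edge $e=uw$ if
$\pi_e(a_u)=\lambda_w$. The \emph{value} is the largest fraction of edges
satisfied by a labeling. Let $E_u$ and $E_w$ be the sets of edges at $u$ and
$w$. The instance is \emph{$\delta$-smooth} if, for all $u\in U$ and
$a\ne a'$, we have $\pi_e(a)=\pi_e(a')$ for at most a $\delta$ fraction of
$e\in E_u$.

\begin{theorem}[\cite{ALMSS98,Raz98,Fei98,Kho02}]\label{thm:LC}
For every $\delta>0$ there are constants $D,D',|\Sigma|,|\Lambda|$ such that,
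for $\delta$-smooth instances with all left degrees $D$ and all right degrees
$D'$, it is NP-hard to distinguish value $1$ from value at most $\delta$.
\end{theorem}
Appendix~\ref{app:smooth} recalls how smoothness is obtained.

We choose the constants in the following order. First fix $0<\eta\le1/4$ with
$9\sqrt\eta\le\eps$. Next fix $\delta>0$ with
$3\delta^{1/4}\eta^{-3}\le\sqrt\eta$. This fixes $D,D',\Sigma,\Lambda$ and
$b:=|\Sigma||\Lambda|$. Last, let $m$ be a sufficiently large integer.

\subsection{The Construction}
Let $d:=m|E|$ and $q:=mD'$, so that $d=q|W|=Dm|U|$. Index the standard basis
of $\R^d$ as $\mathbf e_{e,s}$, with $e\in E$ and $s\in[m]$. Order the edges at
every vertex. This identifies each $E_u$ with $[D]$, and each block of
coordinates $E_w\times[m]$ with $[q]$.

Fix a rational orthogonal $D\times D$ matrix $H$ with $H_{ij}^2\le3/D$ for all
$i,j$. It exists because the discrete cosine transform has squared entries at
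most $2/D$, and rational matrices are dense in the orthogonal group. For each
$w\in W$ and $\lambda\in\Lambda$, let $Q_{w,\lambda}\in O(q)$ act on the block
of $w$. These matrices are chosen in Section~\ref{sec:derand}.

There is one part for each $(u,i,s)\in U\times[D]\times[m]$. It contains, for
each $a\in\Sigma$, an element $(u,i,s,a)$ with vector
\[
 v_{u,i,s,a}:=\sum_{e=uw\in E_u}H_{e,i}\;Q_{w,\pi_e(a)}\,\mathbf e_{e,s}.
\]

\begin{lemma}[Completeness]\label{lem:complete}
If the instance has value $1$, some transversal is an orthonormal basis.
\end{lemma}
\begin{proof}
Take a labeling that satisfies all edges, and choose the label $a_u$ in every
part $(u,i,s)$. The chosen vectors are the columns of
$\bigl(\bigoplus_wQ_{w,\lambda_w}\bigr)\bigl(\bigoplus_uH\otimes I_m\bigr)$,
which is orthogonal.
\end{proof}

Now let $S$ be any set of $d$ elements, and $V:=V_S$. Let $X_{w,\lambda}$ be
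the $q\times d$ matrix with rows $E_w\times[m]$ and columns $S$, defined as
follows. Its entry in row $(e,s)$ and column $(u,i,s',a)$ is $H_{e,i}$ if
$e\in E_u$, $s=s'$ and $\pi_e(a)=\lambda$, and is zero otherwise. The block of
rows of $V$ belonging to $w$ is then
\begin{equation}\label{eq:block}
 V_w=\sum_\lambda Q_{w,\lambda}X_{w,\lambda}.
\end{equation}
Stack all the $X_{w,\lambda}$ into one matrix $X$. The columns of $X$ with a
given label $a$ are orthonormal. Also, $V$ is obtained from $X$ by multiplying
with a matrix of operator norm $|\Lambda|^{1/2}$. Hence
\begin{equation}\label{eq:norms}
 \|X\|_F^2=d,\qquad\|X\|^2\le|\Sigma|,\qquad\|V\|^2\le b .
\end{equation}
Let $\mu_w(\lambda):=\|X_{w,\lambda}\|_F^2/q$ be the mass of label $\lambda$ at
$w$. For uniformly random $w$ we have $\E_w\|\mu_w\|_1=1$.

\subsection{Spreading of Labels}
\begin{lemma}\label{lem:spread}
If the instance has value at most $\delta$, then
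$\E_w\|\mu_w\|_2\le\sqrt6\,\delta^{1/4}$ for every $S$.
\end{lemma}
\begin{proof}
Let $f_u(a)\in[0,1]$ be the fraction of pairs $(i,s)$ with $(u,i,s,a)\in S$.
Then $\E_u\|f_u\|_1=1$. Let $\lambda_w$ maximize $\mu_w$, and for $e=uw$ put
\[
 Y_e:=\sum_af_u(a)\,\one[\pi_e(a)=\lambda_w].
\]
As $H_{ij}^2\le3/D$, we have $\|\mu_w\|_\infty\le3\,\E_{e\in E_w}Y_e$.

Let $p_u:=\max_a\Pr_{e=uw\in E_u}[\pi_e(a)=\lambda_w]$. The bound on the value
gives $\E_up_u\le\delta$. Expand $Y_e^2$, and use $f_u(a)\le1$ for the diagonal
terms and smoothness for the others. This gives
\[
 \E_{e\in E_u}Y_e^2\le p_u\|f_u\|_1+\delta\|f_u\|_1^2 .
\]
By Cauchy--Schwarz,
$\E_eY_e\le\E_u\sqrt{p_u\|f_u\|_1}+\sqrt\delta\,\E_u\|f_u\|_1\le2\sqrt\delta$.
So $\E_w\|\mu_w\|_\infty\le6\sqrt\delta$. The lemma follows from
$\|\mu_w\|_2^2\le\|\mu_w\|_1\|\mu_w\|_\infty$ and Cauchy--Schwarz again.
\end{proof}

\subsection{Independent Random Rotations}
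The constant $e$ enters through the next lemma, a one-sided form of the
Marchenko--Pastur law. It is proved in Appendix~\ref{app:mp}.

\begin{lemma}\label{lem:mp}
Let $r_1,\dots,r_d$ be independent bounded random vectors in $\R^d$, and let
$C_j:=\E\,r_jr_j^\top$. Suppose $\sum_j\tr C_j=d$, and put
$\gamma:=\frac1d\sum_j\|C_j\|$. Then for $0<\eta\le1/4$,
\[
 \frac1d\,\E\log\det\Bigl(\eta^2I+\sum_jr_jr_j^\top\Bigr)
 \le-1+5\sqrt\eta+\gamma\eta^{-3}.
\]
\end{lemma}

\begin{lemma}\label{lem:haar}
Suppose the instance has value at most $\delta$, and the $Q_{w,\lambda}$ are
independent and Haar distributed on $O(q)$. Then for every fixed $S$,
\[
 \frac1d\,\E\log\det(\eta^2I+VV^\top)\le-1+6\sqrt\eta .
\]
\end{lemma}
\begin{proof}
Multiply each row of each $Q_{w,\lambda}$ by an independent random sign. This
does not change the distribution of $V$. Condition on the matrices, so that
only the signs are random. By \eqref{eq:block}, the rows of $V$ are now
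independent. A row in the block of $w$ has the form
$\sum_\lambda\pm X_{w,\lambda}^\top\theta_\lambda$, where $\theta_\lambda$ is
the corresponding row of $Q_{w,\lambda}$. Its second moment matrix is
\[
 C=\sum_\lambda X_{w,\lambda}^\top\theta_\lambda\theta_\lambda^\top X_{w,\lambda}.
\]
The traces of these matrices sum to $\|X\|_F^2=d$. As $V$ is square, $VV^\top$
and $V^\top V$ have the same spectrum, so Lemma~\ref{lem:mp} applies. It
remains to bound the expectation of $\gamma$ over the matrices.

Let $N_{\lambda\lambda'}:=X_{w,\lambda}X_{w,\lambda'}^\top$. By
\eqref{eq:norms}, $\|N_{\lambda\lambda'}\|_F^2\le q|\Sigma|^2$, and by
definition $\tr N_{\lambda\lambda}=q\mu_w(\lambda)$. The $\theta_\lambda$ are
independent uniform unit vectors. So for $\lambda\ne\lambda'$,
\[
 \E(\theta_\lambda^\top N_{\lambda\lambda'}\theta_{\lambda'})^2
 =\frac{\|N_{\lambda\lambda'}\|_F^2}{q^2},\qquad
 \E(\theta_\lambda^\top N_{\lambda\lambda}\theta_\lambda)^2
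 =\frac{(\tr N_{\lambda\lambda})^2+2\|N_{\lambda\lambda}\|_F^2}{q(q+2)} .
\]
Summing over all pairs gives $\E\|C\|_F^2\le\|\mu_w\|_2^2+2b^2/q$. Since
$\|C\|\le\|C\|_F$, Lemma~\ref{lem:spread} yields
$\E\gamma\le\sqrt6\,\delta^{1/4}+b\sqrt{2/q}\le3\delta^{1/4}$ for large $m$.
By the choice of $\delta$, $\eta^{-3}\,\E\gamma\le\sqrt\eta$.
\end{proof}

\subsection{One Choice of Rotations for All Instances}\label{sec:derand}
We need the bound for all $S$ at once, with matrices that are not random. We
use concentration of measure~\cite[Theorem~5.17]{Mec19}. If $T$ is an
$L$-Lipschitz function on $SO(q)^K$, for the Euclidean distance on matrix
entries, then under Haar measure
\begin{equation}\label{eq:conc}
 \Pr[T\ge\E T+s]\le\exp\bigl(-(q-2)s^2/(24L^2)\bigr)\qquad(s>0).
\end{equation}
In this subsection, implied constants may depend on $\eta$ and $\delta$, but
not on $m$ or on the instance.

Fix a polynomial $J$, of degree $t$, with
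$|J(\zeta)-\log(\eta^2+\zeta)|\le\sqrt\eta$ on $[0,b]$. Let $T_w$ be $1/q$
times the trace of the $(w,w)$ block of $J(VV^\top)$. By \eqref{eq:norms}, for
every choice of the rotations,
\begin{equation}\label{eq:approx}
 \Bigl|\,\E_wT_w-\frac1d\log\det(\eta^2I+VV^\top)\Bigr|\le\sqrt\eta .
\end{equation}
Color $W$ greedily with a fixed set of $O(1)$ colors, so that distinct vertices
at distance at most $4t+2$ get different colors. We set
\[
 Q_{w,\lambda}:=\bar Q_{\mathrm{color}(w),\lambda},
\]
where $\bar Q\in O(q)^K$ has one matrix for each pair of a color and a label.
Thus $K=O(1)$.

\begin{lemma}\label{lem:gadget}
For large enough $m$ there is a rational $\bar Q\in O(q)^K$ such that
$T_w(\bar Q)<\E T_w+\sqrt\eta$ for every instance, every $S$ and every $w$.
Here $\E$ refers to independent Haar matrices $Q_{w,\lambda}$, as in
Lemma~\ref{lem:haar}.
\end{lemma}
\begin{proof}
The $(w',w'')$ block of $VV^\top$ is
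\[
 \sum_{\lambda',\lambda''}Q_{w',\lambda'}\,
 \bigl(X_{w',\lambda'}X_{w'',\lambda''}^\top\bigr)\,Q_{w'',\lambda''}^\top ,
\]
and it vanishes unless $w'$ and $w''$ have a common neighbor. So $T_w$ is a
linear combination of $O(1)$ normalized traces, with coefficients $O(1)$. Each
is the trace of a product of at most $2t$ rotations or their transposes, and at
most $t$ fixed $q\times q$ matrices of norm at most $|\Sigma|$. Only vertices
in the ball of radius $2t+1$ around $w$ are involved. This has three
consequences.

First, the right vertices in the ball have distinct colors. So for Haar
distributed $\bar Q$, the mean of $T_w(\bar Q)$ equals $\E T_w$.

Second, the function $\bar Q\mapsto T_w(\bar Q)$ is determined by the ball
(with its colors, edge positions and maps $\pi_e$), and by the elements of $S$
at its left vertices. There are $O(1)$ such balls, and each carries $O(m)$
elements. So only $2^{O(m)}$ different functions arise, over all instances,
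all $S$ and all $w$.

Third, each function is $O(m^{-1/2})$-Lipschitz, because
$|\tr N|\le\sqrt q\,\|N\|_F$ for a $q\times q$ matrix $N$.

Negating the first rows of some of the $K$ matrices maps $SO(q)^K$ onto any
given component of $O(q)^K$. This map is a measure-preserving isometry and
moves points by at most $2\sqrt K$. So the means of $T_w$ on the components
differ by $O(m^{-1/2})$, and \eqref{eq:conc} holds on each component. For large
$m$ we get $\Pr[T_w(\bar Q)\ge\E T_w+\sqrt\eta]\le e^{-\Omega(m^2)}$. By a
union bound, some $\bar Q$ satisfies all $2^{O(m)}$ strict inequalities. They
define an open subset of $O(q)^K$, which therefore contains a rational point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The integer $m$ and the matrices $H$ and $\bar Q$ depend only on $\eps$. So the
reduction is deterministic and runs in polynomial time. Value $1$ gives the Yes
case by Lemma~\ref{lem:complete}. Suppose the value is at most $\delta$, and
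let $|S|=d$. We use \eqref{eq:approx} and Lemma~\ref{lem:gadget}, and then
\eqref{eq:approx} and Lemma~\ref{lem:haar} for the independent rotations:
\[
 \frac1d\log\det(V_S)^2\le\frac1d\log\det(\eta^2I+VV^\top)
 \le\E_w\E T_w+2\sqrt\eta\le-1+9\sqrt\eta\le-1+\eps .\qedhere
\]
\end{proof}

\appendix
\section{Smooth Label Cover}\label{app:smooth}
Without the smoothness condition, Theorem~\ref{thm:LC} follows by applying
parallel repetition~\cite{Raz98} to the regular form of gap
3SAT~\cite{ALMSS98,Fei98}. The following step, in the manner of
Khot~\cite{Kho02}, adds smoothness.

Let $T:=\lceil1/\delta\rceil$. The new left vertices are the tuples
$(u_1,\dots,u_T)\in U^T$, with labels in $\Sigma^T$. For each $j\in[T]$ and
each edge $e=u_jw$, join this tuple to the right vertex obtained by replacing
$u_j$ with $w$. The map on this edge applies $\pi_e$ in coordinate $j$ and
copies the other coordinates.

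The new graph is biregular with constant degrees, and value $1$ is preserved.
Fixing $j$ and the vertices in the other coordinates leaves a copy of the old
instance with additional constraints, so the value does not increase. Two
distinct labels can have the same image only if $j$ is the single coordinate in
which they differ. This happens for at most a $1/T\le\delta$ fraction of the
edges at a left vertex.

\section{Proof of Lemma~\ref{lem:mp}}\label{app:mp}
We adapt the leave-one-out proof of the Marchenko--Pastur law;
see~\cite{BS10}.

{\bf Normalization.}
Let $T:=\eta I+\sum_jC_j$, $\tilde r_j:=T^{-1/2}r_j$,
$\tilde C_j:=\E\,\tilde r_j\tilde r_j^\top$ and
$G:=\sum_j\tilde r_j\tilde r_j^\top$. Then $\sum_j\tilde C_j\preceq I$ and
$\|\tilde C_j\|\le\|C_j\|/\eta$. For $t>0$, put
\[
 \mathcal L(t):=\frac1d\,\E\log\det(tI+G),\qquad
 s(t):=\mathcal L'(t)=\frac1d\,\E\tr(tI+G)^{-1}.
\]
We have $\eta^2I\preceq\eta T$, and $\det T\le(1+\eta)^d$ by AM--GM. So the
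quantity in the lemma is at most $\eta+\mathcal L(\eta)$. By concavity of
$\log\det$, we also have $\mathcal L(1/\eta)\le\log(1+1/\eta)$.

{\bf The resolvent.}
Fix $t\ge\eta$. Let $R:=(tI+G)^{-1}$, let $R_j$ be the same matrix with the
$j$th term of $G$ removed, and let $\varphi(y):=y/(1+y)$. By the
Sherman--Morrison formula,
\[
 d-t\tr R=\sum_j\tilde r_j^\top R\,\tilde r_j
 =\sum_j\varphi\bigl(\tilde r_j^\top R_j\tilde r_j\bigr).
\]
The matrix $R_j-R$ is PSD, of rank at most one and norm at most $1/t$. By
independence,
\[
 \E\,\tilde r_j^\top R_j\tilde r_j=\E\tr(\tilde C_jR_j)
 \le\E\tr(\tilde C_jR)+\|C_j\|/\eta^2 .
\]
The average of the right side over $j$ is at most $s(t)+\gamma'$, where
$\gamma':=\gamma/\eta^2$. The function $\varphi$ is increasing, concave and
$1$-Lipschitz on $[0,\infty)$. So $1-ts(t)\le\varphi(s(t))+\gamma'$, that is,
\[
 ts(t)-\frac1{1+s(t)}\ge-\gamma' .
\]
The map $s\mapsto ts-1/(1+s)$ has derivative at least $t$. It vanishes at the
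positive solution $s_0(t)$ of $ts_0(1+s_0)=1$. Hence
$s(t)\ge s_0(t)-\gamma'/t$.

{\bf Integration.}
Substituting $t=1/(s_0(1+s_0))$ shows that an antiderivative of $s_0$ is
\[
 \Theta(t):=\frac1{1+s_0(t)}+\log\Bigl(1+\frac1{s_0(t)}\Bigr).
\]
As $s_0(1/\eta)\le\eta$, we have $\Theta(1/\eta)\ge1-\eta+\log(1+1/\eta)$. As
$s_0(\eta)\ge\eta^{-1/2}-1\ge1/(2\sqrt\eta)$, we have
$\Theta(\eta)\le2/s_0(\eta)\le4\sqrt\eta$. Therefore
\[
 \eta+\mathcal L(\eta)=\eta+\mathcal L(1/\eta)-\int_\eta^{1/\eta}s(t)\,dt
 \le-1+2\eta+4\sqrt\eta+2\gamma'\log(1/\eta).
\]
Since $2\eta\le\sqrt\eta$ and $2\log(1/\eta)\le1/\eta$, the lemma
follows.\qed

\end{document}
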